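\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Exponential convergence of a space-time $hp$ finite element method
for the wave equation in polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the wave equation in an arbitrary polygon, with piecewise
analytic data that satisfy no compatibility condition beyond finite energy.
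The solution has travelling fronts, which are reflected at the sides and
repeatedly diffracted at the corners. In general, methods on prismatic
space-time meshes then converge at best algebraically, however the meshes and
degrees are adapted. We introduce a least-squares method that uses
discontinuous polynomials on meshes graded towards finitely many planes and
light cones. Its $L^\infty(L^2)$ error with $\cN$ unknowns is proved to be at
most $C\exp(-c\,\cN^{1/6})$. The meshes are independent of the data, and the
minimised functional is an \emph{a posteriori} error bound that decays at the
same rate. The proof rests on analytic estimates for multiply diffracted waves
that hold up to the fronts and the shadow boundaries.
\end{abstract}

\section{Introduction}

Travelling fronts are a main reason for using space-time finite element methods
for waves. A front occupies a small part of the space-time domain, and one would
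like to resolve it with few unknowns while keeping control of the error. This
aim has driven the \emph{a posteriori} analysis of the wave equation
\cite{Johnson,BS,GLM,CE,CMV} and the design of algorithms with dynamic mesh
modification \cite{GLS}. Dong, Georgoulis, Mascotto and Wang \cite{DGMW} proved
$L^\infty(L^2)$ error bounds for a method of arbitrary order with changing
meshes in convex domains. Their experiments show exponential convergence in the
polynomial degrees for a smooth solution, and they use adaptivity to follow the
fronts of a nonsmooth one. This raises the question of whether the exponential
rate can be retained when fronts are present.

For elliptic problems in polygons with piecewise analytic data, the $hp$ version
converges exponentially in spite of corner singularities \cite{BG,Schwab}. The
same holds for the time discretisation of parabolic problems with incompatible
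initial data \cite{SS}. For the wave equation in polygons, corner refinement
\cite{MS,BMPS} and sparse space-time grids \cite{BMPS,FMPP} give algebraic rates
under smoothness or compatibility assumptions. Without such assumptions, even
constant data launch a front from every side. Every corner hit by a front may
emit a new one, and the new front touches the old one along a shadow boundary.
We know of no exponential convergence result that covers this situation. The
closest results concern time-harmonic scattering: boundary element spaces with
built-in phases converge exponentially, at a cost that depends only mildly on
the frequency, for convex polygons \cite{HLM} and for a restricted class of
nonconvex ones \cite{CHLT}. In the time domain, a surrogate model based on ray
tracing is proposed in \cite{PNP}.

In this work we prove exponential convergence for every polygon, every final
time and all piecewise analytic data of finite energy. The main result,
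Theorem~\ref{thm:main}, reads
\[
\|u-U_n\|_{L^\infty(L^2)}\le C_{\rm rel}\,\eta_n(U_n)\le C\exp(-c\,\cN^{1/6}),
\]
where $U_n$ is the discrete solution, $\cN$ is the number of unknowns and
$\eta_n$ is a computable residual functional. No convexity, rationality of the
angles or general position of the corners is assumed. Faces that follow the
fronts are essential: on prismatic meshes, such as those of \cite{DGMW}, the
error for constant data cannot decay faster than $\cN^{-3/2}$
(Proposition~\ref{prop:barrier}).

The proof has two main steps. First, we write the solution as a finite sum of
plane and circular waves. Each circular wave is shown to be holomorphic in its
retarded time, radius and angle, with radii of convergence proportional to the
distance from the front, the apex and the shadow boundaries, respectively.
Second, we replace these three coordinates by two affine functions and one
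quadratic function of $(t,x)$. This shows that ordinary polynomials approximate
all the waves simultaneously on one mesh.

The integrals that represent the waves go back to Sommerfeld \cite{Som}.
Iterated integrals of the same kind describe multiple diffraction in the work of
\v S\v tov\'\i\v cek \cite{Sto} and of Hannay and Thain \cite{HT}. The location
and microlocal nature of diffracted singularities are studied in
\cite{CT,GL,FHH}. The $hp$ theory needs quantitative analytic bounds after any
number of diffractions, and we prove these, together with the representation
itself. We also draw on least-squares space-time formulations \cite{FGK}, on
polynomials in physical coordinates over curved elements \cite{CDG}, and on
Baker's use of time-integrated test functions \cite{Baker}.

Section~\ref{sec:model} states the problem and Section~\ref{sec:method} the
method. The representation of the solution is derived in
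Section~\ref{sec:waves}. Section~\ref{sec:apost} contains the \emph{a
posteriori} bound and Section~\ref{sec:exp} the proof of exponential
convergence. Section~\ref{sec:concl} discusses the scope of the result.

\section{Model problem}\label{sec:model}

Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz polygon, let $T>0$ and
$Q=(0,T)\times\Omega$. The inner product and norm of $L^2(\Omega)$ are
$(\cdot,\cdot)$ and $\|\cdot\|$. A prime denotes a time derivative, and
$\Box u=u''-\Delta u$. Given $u_0\in H^1_0(\Omega)$, $u_1\in L^2(\Omega)$ and
$f\in L^2(Q)$, let $u$ be the finite energy solution of
\begin{equation}\label{eq:wave}
\Box u=f\ \text{ in }Q,\qquad u=0\ \text{ on }(0,T)\times\partial\Omega,\qquad
u(0)=u_0,\quad u'(0)=u_1 .
\end{equation}
We fix a conforming triangulation $\cT$ of $\Omega$ into open triangles; it is
never refined. The data are called \emph{piecewise analytic} if, for each
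$\triangle\in\cT$, the restrictions of $u_0,u_1$ to $\triangle$ extend
analytically to a neighbourhood of $\overline\triangle$, and that of $f$ to a
neighbourhood of $[0,T]\times\overline\triangle$. In particular, $\nabla u_0$,
$u_1$ and $f$ may jump across edges and need not vanish on $\partial\Omega$.

Let $A$ be the Dirichlet Laplacian $-\Delta$ in $L^2(\Omega)$. There is
$\varepsilon\in(0,\frac12)$ such that \cite{Grisvard}
\begin{equation}\label{eq:reg}
D(A)\subset H^{3/2+\varepsilon}(\Omega)\subset L^\infty(\Omega).
\end{equation}
If $\omega$ is $\Omega$ or a triangle of $\cT$ and $\ell\subset\overline\omega$
is a segment, then
\begin{equation}\label{eq:trace}
\|g\|_{L^2(\ell)}\le C|\ell|^{\varepsilon}\|g\|_{H^{1/2+\varepsilon}(\omega)} .
\end{equation}
This follows by extension to $\mathbb R^2$, the trace theorem on a line, and
$H^\varepsilon(\mathbb R)\subset L^{2/(1-2\varepsilon)}(\mathbb R)$. Constants
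$C,c>0$ may change between occurrences. They depend only on $\Omega$, $\cT$, $T$
and, in Sections~\ref{sec:waves} and~\ref{sec:exp}, on the data.

The next observation is a variant of the known slow decay of Kolmogorov widths
for waves \cite{GU}.

\begin{proposition}[Algebraic barrier on prismatic meshes]\label{prop:barrier}
Let $u_0=0$, $u_1=1$ and $f=0$. Every function
$U(t,x)=\sum_{l=1}^{\cN}\varphi_l(t)\psi_l(x)$ satisfies
$\|u-U\|_{L^2(Q)}\ge c\,\cN^{-3/2}$.
\end{proposition}
\begin{proof}
Take coordinates $(z,y)$ at the midpoint of a side, with $z$ along the inward
normal. By finite speed of propagation, $u=\min(t,z)$ for $(t,z,y)\in(0,a)^3$
if $a$ is small. The integral operator with kernel $\min(t,z)$ on $(0,a)$ has
eigenvalues $a^2\pi^{-2}(l-\frac12)^{-2}$, $l\ge1$. For fixed $y$, the kernel
$U$ has rank at most $\cN$. Its squared $L^2$ distance from $\min(t,z)$ is
therefore at least the sum of the squared eigenvalues with $l>\cN$. It remains
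to integrate in $y$.
\end{proof}

Polynomial spaces on prisms have bases of product form. The bound thus applies
to any choice of mesh changes, local time steps and degrees on such meshes.

\section{A space-time finite element method}\label{sec:method}

\subsection{Beams}\label{sec:beams}

Glue a second copy of $\overline\Omega$ to the first along the boundary. This
gives a closed surface $X$, which we orient, and an isometry $\iota$ exchanging
the two sheets. The two copies of $\cT$ triangulate $X$; let $\cV$ be the set of
vertices. The surface is flat away from $\cV$. Near a vertex it is a cone of
some total angle $\Theta>0$, which may equal $2\pi$. Geodesics of $X$ project to
billiard trajectories in $\Omega$. A \emph{ray} is a geodesic, stopped when it
reaches a vertex. Put $T_*=T+1$. We use two kinds of families of rays.
\begin{itemize}
\item A \emph{plane wave} consists of the rays that leave an edge of $\cT$
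perpendicularly, towards one of its two sides in $X$. Its \emph{phase} $\phi$ is
the distance travelled, and its start time is $t_0=0$.
\item A \emph{circular wave} is given by a vertex, a start time $t_0\in[0,T_*)$
and a direction $\theta_0$ at that vertex. It consists of the rays with
directions $\theta\in I=(\theta_0,\theta_0+\Theta)$. Its phase is $\phi=t_0+r$,
where $r$ is the distance travelled.
\end{itemize}

Cut a wave along each of its rays that reaches a vertex with $\phi<T_*$. In a
circular wave, add finitely many cuts so that all openings are less than
$\pi/2$. We call the resulting parts, restricted to $\phi<T_*$, \emph{beams}.
A beam is an open rectangle or circular sector $B\subset\mathbb R^2$, together
with the orientation preserving local isometry $j:B\to X\setminus\cV$ that
follows the rays. The map $j$ extends continuously to $\overline B$.

The two sides of $B$ that run along the rays are its \emph{flanks}. A
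\emph{knot} is a point of a flank, other than the apex of a sector, that has
phase less than $T_*$ and is mapped to a vertex. Near a knot, $j$ preserves
polar coordinates up to a rotation; it may wrap $B$ around the vertex several
times. Between knots, a flank is mapped to a geodesic.

We start with the two plane waves of every edge of $\cT$, which form generation
$0$. Every knot $x_*$ of every beam then \emph{generates} a circular wave of the
next generation. Its vertex is $j(x_*)$, its start time is $\phi(x_*)$, and
$\theta_0$ is the direction in which the flank leaves the vertex. The two beams
adjacent to a cut are treated separately, because their flanks may part at a
vertex. The endpoints of an edge are knots of its plane waves.

For a triangle $\triangle\in\cT$ and a beam $B$, a connected component of
$j^{-1}(\triangle)$ or of $j^{-1}(\iota\triangle)$ is called a \emph{branch}
over $\triangle$. It has sign $+$ in the first case and $-$ in the second.

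\begin{lemma}[Finiteness]\label{lem:finite}
There are finitely many waves, beams and branches. On each branch, $j$ or
$\iota\circ j$ is the restriction of a Euclidean motion $\mathsf m$, and the
image of the branch is $\mathsf m(B)\cap\triangle$.
\end{lemma}
\begin{proof}
A sufficiently short geodesic arc can cross only edges that issue from a single
vertex, and it subtends an angle less than $\pi$ there. Hence a ray of length at
most $T_*$ crosses a bounded number of edges, and only finitely many sequences
of triangles occur. Unfolding such a sequence into the plane fixes the positions
of its vertices. So each wave has finitely many cuts.

Geodesics that start and end at vertices have length at least some $\ell_0>0$.
Thus each flank has finitely many knots, and a wave generated by a circular wave
starts at least $\ell_0$ later than its parent. The construction therefore ends.

On a branch, the local isometry agrees with one of the finitely many unfoldings
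$\mathsf m$. The branch is open and closed in the convex set
$B\cap\mathsf m^{-1}(\triangle)$, so it equals that set.
\end{proof}

When we deal with a branch, we identify $B$ with $\mathsf m(B)$. Then $B$,
$\phi$ and the apex $x_0$ of a sector all live in the plane of $\Omega$.

\subsection{Meshes and the discrete problem}

Consider the lines that contain an edge of $\cT$ or a straight side of $B$ for
some branch. Let $\xi(x)$ be the signed distance to such a line. To each branch
we attach the polynomial
\[
q(t,x)=t-\phi(x)\quad\text{(plane wave)},\qquad
q(t,x)=(t-t_0)^2-|x-x_0|^2\quad\text{(circular wave)}.
\]
Fix $J\in\mathbb N$ such that $2^J$ exceeds all $|\xi|$ and $|q|$ on
$\overline Q$. For $n\ge1$, let $E_n=\{0,2^{-n},2^{-n+1},\dots,2^J\}$. Let
$\cS_n$ be the part in $Q$ of the union of the surfaces
\begin{equation}\label{eq:surfaces}
|\xi(x)|=\tau,\qquad t=\phi(x)+\tau,\qquad t=t_0+\sqrt{|x-x_0|^2+\tau},
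\qquad \tau\in E_n,
\end{equation}
taken over all lines, plane branches and circular branches, respectively. These
are $O(n)$ vertical planes and graphs of $1$-Lipschitz functions of $x$.

The mesh $\cM_n$ consists of the connected components of $Q\setminus\cS_n$. The
space $V_n$ consists of the functions that are polynomials in $(t,x)$ of total
degree at most $n$ on each cell. The complement of $N$ algebraic surfaces of
degree at most two in $\mathbb R^3$ has $O(N^3)$ components \cite{Warren}. Hence
\begin{equation}\label{eq:dim}
\#\cM_n\le Cn^3,\qquad \dim V_n\le Cn^6 .
\end{equation}

Let $\nu=(\nu_t,\nu_x)$ be a unit normal on $\cS_n$. The jump $[\cdot]$ is the
value on the side that $\nu$ points away from, minus the value on the other
side. For $U\in V_n$, with derivatives taken cellwise, set
\[
r_0=\nu_t[U],\qquad r_1=\nu_t[U']-\nu_x\cdot[\nabla U],\qquad
r_2=\nu_t[\nabla U]-\nu_x[U'],
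\]
and
\begin{equation}\label{eq:eta}
\begin{split}
\eta_n(U)^2={}&\|\Box U-f\|_{L^2(Q)}^2
+n\int_{\cS_n}\big(r_0^2+r_1^2+|r_2|^2\big)
+\|U'\|^2_{L^2((0,T)\times\partial\Omega)}\\
&+\|U(0)-u_0\|^2+\|\nabla U(0)-\nabla u_0\|^2+\|U'(0)-u_1\|^2 .
\end{split}
\end{equation}
The method reads:
\begin{equation}\label{eq:method}
\text{find the minimiser $U_n$ of $\eta_n$ over $V_n$.}
\end{equation}
By Theorem~\ref{thm:rel} below, $\eta_n$ with zero data is a norm on $V_n$. So
\eqref{eq:method} is a symmetric positive definite linear system.

\section{Representation of the solution by beams}\label{sec:waves}

From now on, except in Section~\ref{sec:apost}, the data are piecewise analytic.

\subsection{Polynomial data}

For $k\ge3$ there are $u_{0,k}\in H^1_0(\Omega)$, $u_{1,k}$ and $f_k$ that are
polynomials of degree at most $k-2$ over each triangle and satisfy
\begin{equation}\label{eq:data}
\|u_0-u_{0,k}\|_{H^1(\Omega)}+\|u_1-u_{1,k}\|+\|f-f_k\|_{L^2(Q)}\le Ce^{-ck}.
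\end{equation}
This is the standard $p$-version approximation of elementwise analytic functions
\cite{Schwab,Melenk}. These polynomials are bounded in $L^2$, so their monomial
coefficients are bounded by $e^{Ck}$. Over each triangle define
\[
P=\sum_{l\ge0}\Delta^l\Big(\frac{t^{2l}}{(2l)!}\,u_{0,k}
+\frac{t^{2l+1}}{(2l+1)!}\,u_{1,k}+\partial_t^{-2l-2}f_k\Big),
\]
where $\partial_t^{-1}$ is integration from $0$. This polynomial has degree at
most $k$. It solves $\Box P=f_k$ with initial values $u_{0,k},u_{1,k}$. Its
coefficients are bounded by $e^{Ck}$, because $k!/((k-2l)!\,(2l)!)\le2^k$.

A hat denotes the Laplace transform in time. We work in the sector
\[
\Sigma=\{s\in\mathbb C:\ |s|>C_0k,\ |\arg s|<3\pi/4\},
\]
where the large constant $C_0$ depends only on the system of beams. Since
$t^l$ transforms to $l!\,s^{-l-1}$, the coefficients of the polynomial
$\widehat P(s,\cdot)$ are holomorphic and bounded by $e^{Ck}$ on $\Sigma$. With
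$F=su_{0,k}+u_{1,k}+\widehat f_k$ we have $(s^2-\Delta)\widehat P=F$ on each
triangle. The transform of the solution with the polynomial data is
$\widehat u_k=(s^2+A)^{-1}F$. From $\|(s^2+A)^{-1}\|\le(|s|\Re s)^{-1}$ we get
\begin{equation}\label{eq:resolvent}
\|\widehat u_k\|_{D(A)}\le e^{Ck}|s|^2\qquad\text{for }\Re s\ge s_1:=2C_0k .
\end{equation}

Let $\ee(\alpha)=(\cos\alpha,\sin\alpha)$ for $\alpha\in\mathbb C$. To each wave
of Section~\ref{sec:beams} we will attach a solution of $(s^2-\Delta)w=0$ of the
form
\begin{equation}\label{eq:somm}
w(x)=e^{-st_0}\int_{\cC}e^{-s\,x\cdot\ee(\alpha)}S(\alpha,s)\dd\alpha .
\end{equation}
The origin is the apex, or an endpoint of the edge for a plane wave. We often
omit the argument $s$.

\subsection{Plane waves}

Extend $\widehat P$ by zero to the second sheet. Take coordinates $x=(z,y)$ in
which a given edge of $\cT$ lies on $z=0$. Let $g_0(y)$ and $g_1(y)$ be the
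values of $\widehat P$ and $\partial_z\widehat P$ on the side $z<0$ of the edge,
minus those on the side $z>0$. For a polynomial $g=\sum_l c_ly^l$ put
\[
\mathcal Gg(\alpha)=\frac{\cos\alpha}{2\pi\ii}\sum_l
\frac{l!\,c_l}{(-s)^l\sin^{l+1}\alpha},\qquad\text{so that}\qquad
\oint e^{-sy\sin\alpha}\,\mathcal Gg(\alpha)\dd\alpha=g(y)
\]
for a small circle around $0$. The two plane waves of the edge, on $\pm z>0$,
are
\[
w_\pm=\frac12\oint e^{-s(\pm z\cos\alpha+y\sin\alpha)}
\Big(\pm\mathcal Gg_0-\frac{\mathcal Gg_1}{s\cos\alpha}\Big)\dd\alpha .
\]
On $z=0$ they satisfy $w_+-w_-=g_0$ and $\partial_z(w_+-w_-)=g_1$. Hence
\begin{equation}\label{eq:base}
\widehat P+w_+1_{z>0}+w_-1_{z<0}\quad\text{is $C^1$ across the open edge.}
\end{equation}
Each $w_\pm$ has the form \eqref{eq:somm}, where $\cC$ is any small circle
around the direction of propagation $\theta_0$. Take the radius $k/|s|$. On this
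circle, $l!\,|s\sin(\alpha-\theta_0)|^{-l}\le 2^k$ for $l\le k$. Therefore
\begin{equation}\label{eq:plane}
\int_\cC|S|\,|\mathrm d\alpha|\le e^{Ck},\qquad
|s\,x\cdot(\ee(\alpha)-\ee(\theta_0))|\le Ck|x|
\quad\text{for }\alpha\in\cC,\ x\in\mathbb C^2 .
\end{equation}

\subsection{Circular waves}

For $s\in\Sigma$, let $\Gamma_s$ be the curve
\[
\gamma_s(\lambda)=2\ii\int_0^\lambda(s+\mu^2)^{-1/2}\dd\mu,\qquad
\lambda\in\mathbb R .
\]
It depends holomorphically on $s$, and differentiation shows that
\[
\cos\gamma_s=1+2\lambda^2/s,\qquad
\sin\gamma_s=2\ii\lambda\sqrt{s+\lambda^2}/s .
\]
Write $\dot\gamma_s=\mathrm d\gamma_s/\mathrm d\lambda$. We have
$|\dot\gamma_s|\le C/(1+|\lambda|)$ and $|\arg(\dot\gamma_s/\ii)|\le3\pi/8$.
Thus $\Gamma_s$ is a Lipschitz graph over the whole imaginary axis, uniformly in
$s$, and it is oriented upwards. Its real translates $\theta+\Gamma_s$ foliate
$\mathbb C$. Two of them are at distance at least $c|\theta-\theta'|$.

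The addition formula gives
\[
s(\cos(\gamma_s+\mu)-1)=2\lambda^2\cos\mu
-2\ii\lambda\sqrt{s+\lambda^2}\sin\mu+s(\cos\mu-1).
\]
For complex $\mu$ with $|\mu|\le\mu_0$, where $\mu_0$ is a small constant, this
differs from $2\lambda^2$ by at most $\lambda^2/2+C|s||\mu|^2$. Consequently
\begin{equation}\label{eq:gauss}
\big|e^{-sr(\cos(\gamma_s(\lambda)+\mu)-1)}\big|
\le e^{-|r|\lambda^2/2+C|r||s||\mu|^2}
\qquad\text{for }|\arg r|\le\pi/3,\ |\mu|\le\mu_0 .
\end{equation}

We call $S$ \emph{admissible} on an open interval $I$ if it is holomorphic on
$\{(\alpha,s):s\in\Sigma,\ \alpha\in I+\Gamma_s\}$ and, for compact
$I'\subset I$, bounded on $I'+\Gamma_s$ locally uniformly in $s$. For such $S$
we define $w$ in polar coordinates by \eqref{eq:somm}, with
$x\cdot\ee(\alpha)=r\cos(\alpha-\theta)$ and
\[
\cC=\theta^*+\Gamma_s,\qquad\theta^*\in I,\quad|\theta^*-\theta|<\mu_0 .
\]
By \eqref{eq:gauss} and Cauchy's theorem, the integral converges and does not
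depend on $\theta^*$. It solves $(s^2-\Delta)w=0$ for $r>0$ and $\theta$ in a
neighbourhood of the \emph{closed} interval $\overline I$.

We now define $S$ recursively. Let $x_*$ be a knot of a beam that carries
$w^{\rm par}$ and $S^{\rm par}$. Rotate the plane of the beam so that its angles
at $x_*$ agree with the angles at the vertex; the flank then leaves in direction
$\theta_0$. With $t_0=\phi(x_*)$ and polar coordinates centred at $x_*$, we have
near the outgoing flank
\begin{equation}\label{eq:parent}
w^{\rm par}=e^{-st_0}\int_{\cC}e^{-sr\cos(\beta-\theta)}G(\beta)\dd\beta,
\qquad
G(\beta)=e^{-s\,x_*\cdot(\ee(\beta)-\ee(\theta_0))}S^{\rm par}(\beta).
\end{equation}
For a plane parent, $\cC$ is any small circle around $\theta_0$. For a circular
parent, $\cC=\theta^*+\Gamma_s$, with $\theta^*$ any direction of the open beam
close to $\theta_0$. In both cases $\int_\cC|G|\,|\mathrm d\beta|<\infty$.

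For $\alpha\in I+\Gamma_s$, where $I=(\theta_0,\theta_0+\Theta)$, define
\begin{equation}\label{eq:child}
S(\alpha)=\frac{\pm1}{2\pi\ii}\int_\cC\kappa(\beta-\alpha)G(\beta)\dd\beta,
\qquad \kappa(\zeta)=\frac\pi\Theta\cot\frac{\pi\zeta}\Theta .
\end{equation}
Here $\cC$ is taken so close to $\theta_0+\Gamma_s$ that $\alpha$ lies to the
right of $\cC$ and to the left of $\cC+\Theta$. The sign is $+$ if the parent
beam lies on the side $\theta>\theta_0$ of the flank, and $-$ otherwise. By
Cauchy's theorem, $S$ does not depend on the choice of $\cC$. Using a fixed
circle, or the parametrisation $\theta^*+\gamma_s(\lambda)$ with fixed
$\theta^*$, one sees that $S$ is admissible on $I$.

\begin{lemma}[Cancellation along a flank]\label{lem:cancel}
Let $w$ be the wave defined by \eqref{eq:child}. For $\theta$ near $\theta_0$,
put $w_>(r,\theta)=w(r,\theta)$ and $w_<(r,\theta)=w(r,\theta+\Theta)$. Then
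$w_>-w_<=\mp w^{\rm par}$. Hence the sum of the parent beam and the two sides of
$w$ is smooth across the flank, from $x_*$ up to the next knot.
\end{lemma}
\begin{proof}
Take $\mu>0$ small and $\cC$ between the curves $\theta_0\pm\mu+\Gamma_s$. Since
$\kappa$ has period $\Theta$, the functions $w_>$ and $w_<$ are integrals of the
same expression over these two curves. Insert \eqref{eq:child} and exchange the
integrals. For fixed $\beta\in\cC$, the difference of the two integrals in
$\alpha$ is
\[
\frac1{2\pi\ii}\oint e^{-sr\cos(\alpha-\theta)}\kappa(\beta-\alpha)\dd\alpha
=-e^{-sr\cos(\beta-\theta)} .
\]
Indeed, the contour closes at infinity by \eqref{eq:gauss} and encloses only the
pole $\alpha=\beta$. Comparison with \eqref{eq:parent} gives the identity. It
reads $w_>+w^{\rm par}=w_<$ for the upper sign, and $w_>=w_<+w^{\rm par}$ for
the lower sign.
\end{proof}

The next lemma is the key estimate. Let $M\ge1$ be the number of generations of
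circular waves, and call $a=e^{s\phi}w$ the \emph{amplitude} of a wave.

\begin{lemma}[Analytic bounds for the amplitudes]\label{lem:amp}
Fix $R>0$; the constants may depend on $R$. Every amplitude is holomorphic in
$s\in\Sigma$ and has the following properties.
\begin{enumerate}
\item[(i)] For a plane wave, $a$ is entire in $x$, and $|a|\le e^{Ck}$ for
$x\in\mathbb C^2$ with $|x|\le R$.
\item[(ii)] For a circular wave, let $\theta$ be a direction of one of its closed
beams, at angular distance $d$ from the nearest flank. Then $a(s,r,\theta')$
extends holomorphically to
\[
0<|r|<R,\qquad|\arg r|<\pi/3,\qquad|\theta'-\theta|<c\,(d+|s|^{-1/2}),
\]
and there $|a|\le e^{Ck}|s|^M(1+|\log|r||)$.
\item[(iii)] For a circular wave and fixed $s$, $w=o(|\log r|)$ as
$r\downarrow0$, uniformly in $\theta\in\overline I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Holomorphy in $s$ follows from \eqref{eq:somm} with a fixed circle or a fixed
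$\theta^*$. Assertion (i) follows from \eqref{eq:plane}.

\emph{Upper bound on $S$.} Put $\rho=(k/|s|)^{1/2}\le C_0^{-1/2}$. We take $C_0$
so large that $M\rho$ is small compared with $\mu_0$ and with the openings of
all circular beams. We claim that a circular wave of generation $g$ satisfies
\begin{equation}\label{eq:Sbound}
|S|\le e^{Ck}|s|^g\quad\text{on }\theta+\Gamma_s,\qquad
\text{if }\theta\in I\text{ and }\operatorname{dist}(\theta,\partial I)\ge g\rho .
\end{equation}
For $g=1$, take the circle of radius $k/|s|=\rho^2$ in \eqref{eq:child}. Then
$\int_\cC|G|\,|\mathrm d\beta|\le e^{Ck}$ by \eqref{eq:plane}.

For $g>1$, take $\theta^*$ in the parent beam at distance $(g-1)\rho$ from
$\theta_0$. The induction hypothesis bounds $S^{\rm par}$ on $\cC$. We have
$x_*=L\,\ee(\theta_0)$ with $\ell_0\le L\le T_*$, and $|s|\rho^2=k$. So
\eqref{eq:gauss} gives $\int_\cC|G|\,|\mathrm d\beta|\le e^{Ck}|s|^{g-1}$.

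In both cases, the curves in \eqref{eq:Sbound} are at distance at least $c\rho$
from $\cC+\Theta\mathbb Z$. Hence $|\kappa|\le C/\rho\le C|s|$ in
\eqref{eq:child}, and \eqref{eq:Sbound} follows.

\emph{Proof of (ii).} Let $d'=\operatorname{dist}(\theta,\partial I)\ge d$.
Suppose first that $d'\ge2g\rho$. Choosing $\theta^*=\theta'$ gives
\[
a(s,r,\theta')=\int_{\mathbb R}e^{-2r\lambda^2}
S(\theta'+\gamma_s(\lambda))\,\dot\gamma_s(\lambda)\dd\lambda
\]
for real $\theta'$. Now let $\theta'$ be complex. Each point of
$\theta'+\Gamma_s$ lies on a real translate $\theta''+\Gamma_s$ with
$|\theta''-\theta|\le C|\theta'-\theta|$. This is at most $d'/2$ on the disc in
(ii), if $c$ is small, because $|s|^{-1/2}\le\rho\le d'$. Thus the formula
provides the extension, and \eqref{eq:Sbound} applies to the integrand.

If $d'<2g\rho$, fix $\theta^*\in I$ at distance $g\rho$ from the nearest end of
$I$. Then $|\theta'-\theta^*|\le C\rho$ on the disc in (ii). The integral over
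$\theta^*+\Gamma_s$ provides the extension, and \eqref{eq:gauss} and
\eqref{eq:Sbound} apply. In both cases we conclude with
\[
\int_{\mathbb R}\frac{e^{-|r|\lambda^2/2}}{1+|\lambda|}\dd\lambda
\le C(1+|\log|r||).
\]

\emph{Proof of (iii).} Finitely many values of $\theta^*$ serve all
$\theta\in\overline I$, so fix one. The function $\kappa$ has opposite limits at
$\pm\ii\infty$. By dominated convergence in \eqref{eq:child},
$S(\theta^*+\gamma_s(\lambda))$ has opposite limits as $\lambda\to\pm\infty$.
In \eqref{eq:somm}, the range $|\lambda|>r^{-1/2}$ contributes $O(1)$ by
\eqref{eq:gauss}. On the remaining range the exponential equals
$1+O(r(1+\lambda^2))$, and replacing it by $1$ causes an error $O(1)$. What is
left is
\[
\int_{|\lambda|\le r^{-1/2}}S(\theta^*+\gamma_s(\lambda))\,
\dot\gamma_s(\lambda)\dd\lambda .
\]
This is $o(|\log r|)$, since $\dot\gamma_s$ is even and bounded by
$C/(1+|\lambda|)$.
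\end{proof}

\subsection{Summation of the beams}

Choose $T'\in(T,T_*)$ larger than all start times. Let $\chi$ be a smooth
function that equals $1$ on $(-\infty,T']$ and vanishes near and beyond $T_*$.

\begin{proposition}[Beam representation]\label{prop:rep}
For $\Re s\ge s_1$ we have, on each $\triangle\in\cT$,
\[
\widehat u_k=\widehat P+\sum_{\text{branches over }\triangle}
\pm1_B\,\chi(\phi)\,e^{-s\phi}a+\mathcal R,\qquad
\|\mathcal R\|\le e^{Ck}|s|^{M+1}e^{-T'\Re s}.
\]
\end{proposition}
\begin{proof}
Define on $X$
\[
W(x)=\widehat P(x)+\sum_{\text{beams }B}\ \sum_{x'\in j^{-1}(x)}
\chi(\phi(x'))\,w(x').
\]
The sums are finite by Lemma~\ref{lem:finite}. Away from $\cV$, the terms can
fail to be smooth only along the edges of $\cT$ and along flanks. Along an edge,
$\widehat P$ and the two plane waves join in a $C^1$ way by \eqref{eq:base}.

Divide the flanks into portions at their knots, and group the portions as
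follows.
\begin{itemize}
\item The two initial portions along a cut form a group. They belong to the same
wave, which is smooth across the cut up to the first knot.
\item A portion that starts at a knot is grouped with the initial portions of the
two outer flanks of the wave generated at that knot. Lemma~\ref{lem:cancel}
applies to this group. The two phases and their gradients agree along the flank,
so the sum remains $C^1$ after multiplication by $\chi(\phi)$.
\end{itemize}
Every portion belongs to exactly one group. Hence $W$ is $C^1$ and piecewise
smooth on $X\setminus\cV$, and
\[
(s^2-\Delta)W=F1_\Omega+H\quad\text{on }X\setminus\cV,
\]
where $H$ collects the terms containing derivatives of $\chi$. On their
supports, $\phi\ge T'$, and $r\ge c$ for circular waves. Lemma~\ref{lem:amp} and
Cauchy's estimates give $|H|\le e^{Ck}|s|^{M+1}e^{-T'\Re s}$.

Consider on $\Omega$ the function
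\[
Y=W-W\circ\iota-(s^2+A)^{-1}(F+H-H\circ\iota).
\]
Away from $\cV$ it solves $(s^2-\Delta)Y=0$ and vanishes on $\partial\Omega$.
Near a vertex, $Y=o(|\log r|)$ by Lemma~\ref{lem:amp} and \eqref{eq:reg}.
Separate variables around the vertex. Each angular mode is a combination of the
Bessel functions $I_\mu(sr)$ and $K_\mu(sr)$ with $\mu\ge0$, and the growth
bound excludes $K_\mu$. So $Y\in H^1_0(\Omega)$ solves the homogeneous equation
weakly. Since $\Re s>0$, we get $Y=0$. This is the assertion, with
$\mathcal R=-(s^2+A)^{-1}(H-H\circ\iota)$.
\end{proof}

\section{\emph{A posteriori} error upper bound}\label{sec:apost}

The following bound needs no analyticity of the data.

\begin{theorem}[\emph{A posteriori} error bound]\label{thm:rel}
Let $u_0\in H^1_0(\Omega)$, $u_1\in L^2(\Omega)$ and $f\in L^2(Q)$. There is
$C_{\rm rel}$, depending only on $\Omega$, $\cT$ and $T$, such that
\[
\|u-U\|_{L^\infty(L^2)}\le C_{\rm rel}\,\eta_n(U)
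\qquad\text{for all }n\ge1\text{ and }U\in V_n .
\]
\end{theorem}
\begin{proof}
Fix $\bar t\in(0,T]$. Let $\psi$ be a finite sum of eigenfunctions of $A$ with
$\|\psi\|=1$. Put
\[
z(t)=\big(1-\cos((\bar t-t)\sqrt A)\big)A^{-1}\psi\quad\text{for }t\le\bar t,
\qquad z(t)=0\quad\text{for }t>\bar t .
\]
Then $\Box z=\psi$ for $t<\bar t$, $z(\bar t)=z'(\bar t)=0$, and
$\|z''\|+\|z'\|_{H^1(\Omega)}+\|z\|_{D(A)}\le C$. In each cell, for $t<\bar t$,
\[
z'\,\Box U=\partial_t(U'z'+\nabla U\cdot\nabla z)
-\operatorname{div}(z'\nabla U+U'\nabla z)-U'\psi .
\]
Integrate this over the cells. The function $z$ is smooth except at the corners
of $\Omega$. These can be excised, with no contribution in the limit, because
$\nabla z=O(r^{-1/2})$ there. Subtract the corresponding identity for $u$, which
is its weak formulation. We obtain
\begin{align*}
\int_0^{\bar t}(u'-U',\psi)\dd t={}&\int_Q(\Box U-f)z'
-\int_{\cS_n}(r_1z'+r_2\cdot\nabla z)
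+\int_{(0,T)\times\partial\Omega}U'\,\partial_\nu z\\
&+(U'(0)-u_1,z'(0))+(\nabla U(0)-\nabla u_0,\nabla z(0)).
\end{align*}
On each vertical plane and on the lateral boundary, the $L^2$ norms of $z'$ and
$\nabla z$ are bounded by \eqref{eq:reg} and \eqref{eq:trace}. On each graph in
\eqref{eq:surfaces} they are bounded as well, since $z'$ and $\nabla z$ are
bounded in $H^1(0,T;L^2(\Omega))$. There are $O(n)$ surfaces, so the right-hand
side is at most $C\eta_n(U)$. By density of the functions $\psi$,
\[
\Big\|\int_0^{\bar t}(u'-U')\dd t\Big\|\le C\eta_n(U).
\]
Finally, for almost every $x$, the difference
$U(\bar t,x)-U(0,x)-\int_0^{\bar t}U'\dd t$ is a signed sum of the jumps of $U$
across $O(n)$ graphs. On these graphs $|\nu_t|\ge2^{-1/2}$. The $L^2(\Omega)$
norm of the sum is therefore at most $Cn^{1/2}\|r_0\|_{L^2(\cS_n)}$. Adding
$\|U(0)-u_0\|$ completes the proof.
\end{proof}

\section{Exponential convergence}\label{sec:exp}

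We construct a function in $V_n$ for which $\eta_n$ is exponentially small. The
auxiliary parameters $k$, $\delta$ and $m$ appear only in this construction, not
in the method.

\subsection{A regularised solution}

For $\delta\in(0,1)$ put $\omega(s)=(1+\delta s)^{-M-9}$. Define, on each
triangle,
\begin{equation}\label{eq:v}
v(t)=\frac1{2\pi\ii}\int_{\Re s=s_1}e^{st}\,\omega(s)\,
(\widehat u_k-\widehat P)\dd s,\qquad u^*=P+v .
\end{equation}
Both functions are real. We write $\mathsf K$ for any quantity of the form
$e^{Ck}\delta^{-M-9}$. Note that
$|\omega(s)|\le C\min(1,(\delta|s|)^{-M-9})$ on $\Sigma$.

\begin{lemma}[Properties of the regularised solution]\label{lem:ustar}
\leavevmode
\begin{enumerate}
\item[(i)] On each triangle, $\Box u^*=f_k$, $u^*(0)=u_{0,k}$,
$(u^*)'(0)=u_{1,k}$, and the norm of $u^*$ in
$C^2([0,T];H^{3/2+\varepsilon}(\triangle))$ is at most $\mathsf K$.
\item[(ii)] The jumps of $(u^*)'$ and $\nabla u^*$ across interior edges of
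$\cT$, and the trace of $(u^*)'$ on boundary edges, are bounded by
$e^{Ck}\delta^{1/2}$ in $L^2((0,T)\times\text{edge})$.
\item[(iii)] For $t\le T$, on each triangle,
\[
v(t,x)=\sum_{\text{branches}}\pm1_B(x)\,\mathcal A(t-\phi(x),x),\qquad
\mathcal A(\sigma,x)=\frac1{2\pi\ii}\int_{\Re s=s_1}
e^{s\sigma}\omega(s)\,a(s,x)\dd s ,
\]
and $\mathcal A(\sigma,x)=0$ for $\sigma\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:reg} and \eqref{eq:resolvent}, the integral \eqref{eq:v} converges
absolutely in $H^{3/2+\varepsilon}(\triangle)$, together with two time
derivatives, with bound $\mathsf K$. Moving the contour to the right shows that
$v=0$ for $t\le0$. Since $(s^2-\Delta)(\widehat u_k-\widehat P)=0$ on
$\triangle$, we have $\Box v=0$. This proves (i).

The function $\omega$ is the Laplace transform of a gamma probability density
$p_\delta$ with scale $\delta$. As $\widehat u_k\in D(A)$, it has zero trace,
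and neither it nor its gradient jumps across an edge. The jumps and boundary
values of $u^*$ are thus those of $P-p_\delta*P$, where $P$ is extended by zero
to $t<0$, and likewise for the gradient. Since $P(0)\in H^1_0(\Omega)$, the
jumps and boundary values of $(u^*)'$ are those of $P'-p_\delta*P'$. For
$g\in C^1[0,T]$,
\[
|g-p_\delta*g|(t)\le C\|g\|_{C^1}\big(\delta+e^{-t/(2\delta)}\big),
\]
and (ii) follows.

For (iii), insert Proposition~\ref{prop:rep} into \eqref{eq:v}. Moving the
contour to the right shows that $\mathcal R$ contributes nothing for $t\le T$,
and that $\mathcal A=0$ for $\sigma\le0$. Where $\phi<t\le T$ we have
$\chi(\phi)=1$.
\end{proof}

\subsection{Polynomial approximation on the cells}

\begin{lemma}[Approximation away from the vertices]\label{lem:cell}
There is $c_1\in(0,1)$ such that the following holds for all sufficiently large
$m$ with $k\le m\le c_1n$. Put $h=2^{-m}$, and let $K\in\cM_m$ have spatial
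distance at least $h^{1/4}$ from $\cV$. Then there is a real polynomial $\pi_K$
of degree at most $n$ with
\[
\|u^*-\pi_K\|_{C^2(\overline K)}\le\mathsf K\,h .
\]
\end{lemma}
\begin{proof}
The cell lies over one triangle, where $P$ is a polynomial of degree at most
$k\le n$. It suffices to approximate each term in Lemma~\ref{lem:ustar}(iii) and
take real parts. By the construction of the mesh, such a term either vanishes on
$K$, or $K$ lies over $B$ and $\sigma=t-\phi>0$ on $K$. We consider the second
case, and first a circular wave. Here $r\ge h^{1/4}$ on $K$, because $r$ is the
length of a path from a vertex.

\emph{Truncation of the contour.} For $\sigma\ge0$, deform the contour in
$\mathcal A$ to the boundary of $\{|s|>s_1,\ |\arg s|<2\pi/3\}$. Put
$\Lambda=h^{-1/2}$, which exceeds $s_1$ for large $m$. Let $\mathcal A_\Lambda$
be the integral over the part $|s|\le\Lambda$. By Lemma~\ref{lem:amp} and
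Cauchy's estimates, the derivatives of $e^{s(t-\phi)}a$ of order at most two in
$(t,x)$ are bounded on $K$ by $e^{Ck}|s|^{M+2}h^{-2}$ along the contour. Hence
\begin{equation}\label{eq:trunc}
\|\mathcal A-\mathcal A_\Lambda\|_{C^2(\overline K)}
\le\mathsf K\,h^{-2}\Lambda^{-6}=\mathsf K\,h .
\end{equation}

Let $(\sigma,r,\theta)$ be real, with $0\le\sigma\le C$ and $h^{1/2}\le r\le C$,
and let $d$ be as in Lemma~\ref{lem:amp}. Then $\mathcal A_\Lambda$ is
holomorphic for
\begin{equation}\label{eq:discs}
|\sigma'-\sigma|<c(\sigma+\Lambda^{-1}),\qquad|r'-r|<cr,\qquad
|\theta'-\theta|<c(d+\Lambda^{-1/2}).
\end{equation}
It is bounded there by $e^{Ck}\Lambda^{M+2}$. Indeed, $\Re(s\sigma')\le C$ on the
two straight parts of the truncated contour, and $\Re(s\sigma')\le Ck$ on the
arc.

\emph{Polynomial coordinates.} Let $\vartheta<\pi/2$ be the opening of $B$, and
measure $\theta$ from one flank. The distances to the lines of the flanks,
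\[
\xi_1=r\sin\theta,\qquad\xi_2=r\sin(\vartheta-\theta),
\]
are affine in $x$. Together with $q=(t-t_0)^2-r^2$ they determine
\[
r=\frac{(\xi_1^2+\xi_2^2+2\xi_1\xi_2\cos\vartheta)^{1/2}}{\sin\vartheta},\qquad
\tan\theta=\frac{\xi_1\sin\vartheta}{\xi_2+\xi_1\cos\vartheta},\qquad
\sigma=\frac{q}{r+\sqrt{r^2+q}} .
\]
On $K$, the triple $(\xi_1,\xi_2,q)$ lies in a box $I_1\times I_2\times I_3$
whose sides are intervals between consecutive points of $E_m$. Each side is
$[0,h]$ or of the form $[\tau,2\tau]$. Since $r$ is comparable to
$\xi_1+\xi_2$, we have $r\ge h^{1/2}$ on the whole box when $m$ is large.

Take a point of the box and perturb its coordinates by complex numbers of
modulus at most $c'(\xi_1+h)$, $c'(\xi_2+h)$ and $c'(q+h)$, respectively. As
$h\le r^2$, both $r$ and $r+\sqrt{r^2+q}$ change by a factor $1+O(c')$. So
$\sigma$ changes by $O(c')(\sigma+h/r)$. From
\[
\mathrm d\theta=\frac{\xi_2\,\mathrm d\xi_1-\xi_1\,\mathrm d\xi_2}
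{r^2\sin\vartheta},\qquad \frac{\xi_1\xi_2}{r^2}\le d,
\]
the angle changes by $O(c')(d+h/r)$. Moreover $h/r\le\Lambda^{-1}$. For a small
constant $c'$, the perturbed point therefore satisfies \eqref{eq:discs}.

It follows that $\mathcal A_\Lambda$, as a function of $(\xi_1,\xi_2,q)$, is
holomorphic and bounded by $e^{Ck}\Lambda^{M+2}$ in the product of the complex
neighbourhoods of the $I_l$ of radii $c'|I_l|$. Truncate its Chebyshev expansion
at degree $p=\lfloor n/4\rfloor$ in each variable. By Bernstein's estimate, the
error and its derivatives up to order two are bounded by
\[
e^{Ck}\Lambda^{M+2}h^{-2}e^{-cp}.
\]
This is at most $e^{Ck}h$ if $c_1$ is small. The truncated expansion is a
polynomial in $(t,x)$ of degree at most $4p\le n$. Together with
\eqref{eq:trunc}, this settles the circular case.

For a plane wave, the same truncation applies. We use the variables
$(x_1,x_2,q)$ with $q=\sigma$, on the product of a fixed square and one interval
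of $E_m$. By Lemma~\ref{lem:amp}(i), the amplitude is holomorphic and bounded by
$e^{Ck}$ in a fixed complex neighbourhood of the square. The same Chebyshev
estimate concludes the proof.
\end{proof}

\subsection{The main result}

\begin{theorem}[Exponential convergence]\label{thm:main}
Let $\Omega$ be a bounded Lipschitz polygon and $T>0$. Let
$u_0\in H^1_0(\Omega)$, $u_1$ and $f$ be piecewise analytic with respect to
$\cT$. There are $C,c>0$ such that, for all $n\ge1$, the solution of
\eqref{eq:method} satisfies
\[
\|u-U_n\|_{L^\infty(L^2)}\le C_{\rm rel}\,\eta_n(U_n)\le Ce^{-cn}.
\]
In particular, the error is at most $C\exp(-c\,\cN^{1/6})$, where
$\cN=\dim V_n$.
\end{theorem}
\begin{proof}
The first inequality is Theorem~\ref{thm:rel}, and the last statement follows
from \eqref{eq:dim}. Since $U_n$ minimises $\eta_n$, it remains to find
$U^*\in V_n$ with $\eta_n(U^*)\le Ce^{-cn}$ for large $n$.

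Let $m$ be the largest multiple of $4$ not exceeding $c_1n$, and $h=2^{-m}$. At
each vertex choose two nonparallel edges of $\cT$, with signed distances $\xi$
and $\widetilde\xi$. Let $Z\subset Q$ be the union of the cylinders
$\{|\xi|<h^{1/4},\ |\widetilde\xi|<h^{1/4}\}$. Up to a null set, $Z$ is a union
of cells of $\cM_m$. All other cells have distance at least $h^{1/4}$ from
$\cV$. Set $U^*=0$ on $Z$, and $U^*=\pi_K$ on every other $K\in\cM_m$. Then
$U^*\in V_n$, because $\cM_n$ refines $\cM_m$.

\emph{Upper bound on the volume and initial terms.} Outside $Z$, these are at
most $\mathsf Kh+Ce^{-ck}$ by Lemma~\ref{lem:ustar}(i), Lemma~\ref{lem:cell} and
\eqref{eq:data}. Inside $Z$, they are norms of the data. These are at most
$Ch^{1/4}$, since $u_0$, $\nabla u_0$, $u_1$ and $f$ are bounded.

\emph{Upper bound on the face terms outside $\overline Z$.} Over each open
triangle, $u^*$ is locally in $H^2$ with respect to $(t,x)$, by
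Lemma~\ref{lem:ustar}(i) and interior elliptic regularity. So $u^*$ and its
first derivatives do not jump there, and the jumps of $U^*$ and of its first
derivatives are at most $\mathsf Kh$. The area of $\cS_n$ is $O(n)$. On the
edges of $\cT$, including the boundary edges, we have $\nu_t=0$, and
Lemma~\ref{lem:ustar}(ii) applies in addition. The total contribution is at most
$Cn(\mathsf Kh+e^{Ck}\delta^{1/2})$.

\emph{Upper bound on the face terms in $\overline Z$.} Only the vertical sides
of $Z$ contribute. Over each triangle, they stand on a bounded number of
segments of length $O(h^{1/4})$. By \eqref{eq:trace} and
Lemma~\ref{lem:ustar}(i), the $L^2$ norms of $(u^*)'$ and $\nabla u^*$ on these
sides are at most $\mathsf Kh^{\varepsilon/4}$. By Lemma~\ref{lem:cell}, the
same holds for $U^*$.

\emph{Choice of the parameters.} Collecting the bounds gives
\[
\eta_n(U^*)\le Ce^{-ck}
+Cn\big(e^{Ck}\delta^{1/2}+e^{Ck}\delta^{-M-9}h^{\varepsilon/4}\big).
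\]
First take $\delta=e^{-C_1k}$, with $C_1$ so large that the first term in
parentheses is at most $e^{-k}$. The second term is then at most
$e^{C_2k}2^{-\varepsilon m/4}$. Now take $k=\lfloor c_2m\rfloor$, with
$c_2\in(0,1)$ so small that this is also at most $e^{-k}$. Since $k\ge cn$ for
large $n$, the proof is complete.
\end{proof}

\begin{corollary}[Error control at polylogarithmic size]
Under the assumptions of Theorem~\ref{thm:main}, let $0<\mathrm{TOL}<\frac12$.
Solve \eqref{eq:method} for $n=1,2,4,\dots$ until
$C_{\rm rel}\,\eta_n(U_n)\le\mathrm{TOL}$. The loop terminates, and its output
satisfies $\|u-U_n\|_{L^\infty(L^2)}\le\mathrm{TOL}$. All the systems solved
have together at most $C|\log\mathrm{TOL}|^6$ unknowns.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, the loop stops at some $n\le C|\log\mathrm{TOL}|$.
Sum \eqref{eq:dim} over the values of $n$ that were used.
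\end{proof}

\section{Conclusions}\label{sec:concl}

Reflected and diffracted fronts do not prevent exponential convergence for the
wave equation in polygons. As for elliptic problems, geometric grading and
increasing polynomial degrees suffice, provided that the grading is directed
towards the fronts and shadow boundaries as well as the corners. The required
mesh is obtained by finite ray tracing, and the residual functional certifies
the error. The waves of Section~\ref{sec:waves} serve only in the proof; the
method itself uses polynomials.

The result is restricted to two dimensions and constant wave speed, and the
boundary and the data interfaces must be straight. The constants depend on the
number of beams, which may grow rapidly with $T$. We count unknowns and assume
that the integrals in \eqref{eq:eta} are evaluated exactly. Quadrature and
conditioning on the thin curved cells are not analysed, and no computations are
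reported. We do not claim that the exponent $1/6$ is optimal, or that $\eta_n$
is a lower bound for the error. Whether local indicators can find such meshes
without ray tracing remains open.

\end{document}
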